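\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,natbib,a4wide}
\usepackage[colorlinks]{hyperref}

\def\esp{\mathbb E}
\def\pr{\mathbb P}
\def\var{\mathrm{var}}
\def\tr{\mathrm{tr}\,}
\def\diag{\mathrm{diag}}
\def\rmi{\mathrm i}
\def\rme{\mathrm e}
\def\rmd{\mathrm d}
\def\bX{\mathbf X}
\def\bY{\mathbf Y}
\def\one{\mathbf 1}
\def\cY{\mathcal Y}
\def\cI{\mathcal I}
\def\cJ{\mathcal J}
\def\cL{\mathcal L}
\def\cN{\mathcal N}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{hypothesis}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title{Conditional mixing and efficient estimation for the long memory
stochastic volatility process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
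We study a long memory Gaussian sequence seen through an arbitrary memoryless
channel, the main example being the heavy tailed stochastic volatility process.
The hidden sequence is not strongly mixing. We prove that it is absolutely
regular conditionally on the observations if and only if the channel is not
symmetric about the hidden mean, and that the rate is then polynomial. From this
we derive the asymptotic theory of the exact likelihood. Smooth parametric models
are locally asymptotically normal at every asymmetric parameter. Under
identifiability, the maximum likelihood estimator is efficient, and the Wilks and
Bernstein--von Mises theorems hold. The hidden mean is estimated as accurately as
if the hidden sequence were observed, and all other parameters are estimated at
the rate $\sqrt n$. This yields efficient estimators of the tail index, of the
memory parameter and of the limiting conditional distributions after extreme
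events.
\end{abstract}

\section{Introduction}

Financial returns have heavy tails, and their magnitudes stay correlated over
very long horizons. The long memory stochastic volatility (SV) process of
\cite{BCL} and \cite{Harvey} reproduces both facts. It is given by
\begin{equation}\label{eq:sv}
 Y_t=\sigma(X_t)Z_t\;,
\end{equation}
where $\sigma$ is a positive function, the $Z_t$ are i.i.d., and $X=\{X_t\}$ is
an independent stationary Gaussian sequence whose covariances decay like
$t^{2d-1}$, with $0<d<1/2$. The Hurst index is $d+1/2$.

Suppose that $Z_0$ has a regularly varying tail with index $\alpha$. \cite{KS}
showed that extreme observations change the law of the future. For $m>h$, under
a moment condition,
\begin{equation}\label{eq:Psi}
 \Psi(y)=\lim_{x\to\infty}\pr(Y_m\le y\mid Y_1>x,\dots,Y_h>x)
 =\frac{\esp[F_Z(y/\sigma(X_m))\prod_{i=1}^h\sigma^\alpha(X_i)]}
 {\esp[\prod_{i=1}^h\sigma^\alpha(X_i)]}\;.
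\end{equation}
They estimated such limits nonparametrically from the largest observations. The
rate and the limiting law of their estimator depend on the threshold, on $d$ and
on a Hermite rank, and they left practical inference to future work. Behind
their problem are two basic questions about the model. What is the dependence
structure of the volatility once the returns are known? And what is the best
accuracy with which $\alpha$, $d$ or $\Psi$ can be estimated?

The second question concerns the likelihood, which is an $n$-dimensional
integral. It is evaluated in practice by simulation \citep{Brockwell,MKO}, but we
know of no published asymptotic theory for it. The available results for
(\ref{eq:sv}) concern Whittle type estimators \citep{BCL,HMS,Zaffaroni}, which
use only the covariances of $\log Y_t^2$. Likelihood theory exists when a
Gaussian long memory sequence is observed directly \citep{Dahlhaus,CGLL}. It also
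exists when the hidden sequence is a Markov chain with a finite or compact state
space \citep{BRR,DMR}; see \cite{DMOH} for consistency on general spaces. The
central limit theorems for hidden chains rest on the fact that the chain is
mixing \emph{given the observations}, which brings us back to the first question.
The general results on conditional mixing \citep{vH09,TvH} start from an
absolutely regular hidden process, and \cite{vH12} showed that weaker ergodic
properties need not be inherited. Under long memory, $X$ is not even strongly
mixing.

We show that conditioning creates the mixing property which $X$ lacks. We allow
any observation channel, and do not require additive noise, log-concavity,
smoothness in the hidden variable, or moments of $Y_t$. There is exactly one
obstruction, namely symmetry of the channel about the mean of $X$
(Theorem~\ref{theo:mixing}). In the model (\ref{eq:sv}) with centered $X$, this
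means that $\sigma$ is even; otherwise the Hermite rank of $\sigma$ plays no
role. That symmetries of the observations can obstruct conditional mixing was
stressed, for other models, by \cite{RvH}. We then obtain local asymptotic
normality (Theorem~\ref{theo:lan}) and the efficiency of maximum likelihood
(Theorem~\ref{theo:mle}). Unlike those of \cite{KS}, these two statistical
results are for parametric models.

The proof of conditional mixing takes two conditionally independent copies of $X$
and exchanges them on an interval. Exchanges of this kind are used for Gibbs
measures by \cite{vdB} and \cite{Sheffield}, and bounded interaction across a cut
is a classical uniqueness criterion in dimension one \citep{BLP}. Here the
unconditional interaction across a cut is unbounded. However, the two copies
explain the same data, so by the reduction principle of \cite{Taqqu} their low
frequencies almost coincide. This makes the cost of the exchange bounded in mean.

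Section~\ref{sec:mixing} describes the framework and states the mixing theorem.
Section~\ref{sec:estimation} contains the statistical results and their
application to (\ref{eq:Psi}). All these results are proved in
Section~\ref{sec:proofs}. The Appendix gives the facts we need on Gaussian
sequences and on the model in which $X$ is observed.

We use the following notation. For $I\subset\mathbb Z$, $\bX_I=(X_t)_{t\in I}$,
and similarly for $\bY_I$. The $\sigma$-field generated by $Y_1,\dots,Y_n$ is
$\cY_n$. The Fourier coefficients of a function $b$ are
$\hat b(t)=(2\pi)^{-1}\int_{-\pi}^\pi\rme^{\rmi t\lambda}b(\lambda)\,\rmd\lambda$,
and $T_n(b)$ is the matrix $(\hat b(s-t))_{1\le s,t\le n}$. The vector of ones is
$\one$, and $\|\pi-\pi'\|_{TV}=\sup_B|\pi(B)-\pi'(B)|$. The letter $C$ denotes
constants which may change from line to line.

\section{Conditional absolute regularity}
\label{sec:mixing}

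The parameter $\vartheta=(\mu,\theta)$ ranges over a compact box
$\Theta\subset\mathbb R\times\mathbb R^k$ with nonempty interior. Under
$\pr_\vartheta$, the sequence $\{X_t,t\in\mathbb Z\}$ is stationary and Gaussian,
with mean $\mu$ and autocovariance $\gamma_\theta=\hat f_\theta$. Given $X$, the
variables $Y_t$ are independent, and $Y_t$ has density $g_\theta(X_t,\cdot)$ with
respect to a $\sigma$-finite measure $\nu$ on a standard Borel space. We call
$g_\theta$ the channel.

\begin{hypothesis}\label{hypo:f}
We have $f_\theta(\lambda)=|1-\rme^{\rmi\lambda}|^{-2d(\theta)}f^*_\theta(\lambda)$,
where $d$ is continuously differentiable with values in $(0,1/2)$. The function
$f^*_\theta$ is even, positive and $2\pi$-periodic, and $f^*$,
$\partial_\theta f^*$, $\partial_\lambda f^*$, $\partial_\lambda^2f^*$ are
continuous in $(\theta,\lambda)$.
\end{hypothesis}

This covers invertible ARFIMA processes and fractional Gaussian noise.

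We say that $\vartheta$ is \emph{symmetric} if, for almost every $x$,
$g_\theta(\mu+x,\cdot)=g_\theta(\mu-x,\cdot)$ $\nu$-a.e. A \emph{local function}
is a bounded measurable function $\phi$ of $(Y_0,\dots,Y_\ell)$, for some $\ell$.
We write $\phi_t=\phi(Y_t,\dots,Y_{t+\ell})$ and
$e_\phi(\vartheta)=\esp_\vartheta[\phi_0]$. The function $e_\phi$ is smooth in
$\mu$. The first lemma shows that, in the absence of symmetry, some local
function has Hermite rank one, even if no function of a single observation does.

\begin{lemma}\label{lem:rank}
Under Assumption~\ref{hypo:f}, there is a local function $\phi$ with
$\partial_\mu e_\phi(\vartheta)\ne0$ if and only if $\vartheta$ is not symmetric.
\end{lemma}

Define the conditional absolute regularity coefficient
\[
 \beta_\vartheta(R)=\sup_{I,\Lambda}\ \esp_\vartheta\big\|
 \pr_\vartheta(\bX_I\in\cdot\mid\bY_\Lambda,\bX_{\Lambda^c})
 -\pr_\vartheta(\bX_I\in\cdot\mid\bY_\Lambda)\big\|_{TV}\;.
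\]
The supremum is over all finite intervals $I\subset\Lambda$ such that
$\mathrm{dist}(I,\Lambda^c)\ge R$. There is no restriction on the length of $I$.

\begin{theorem}\label{theo:mixing}
Let Assumption~\ref{hypo:f} hold.
\begin{enumerate}[(i)]
\item If $\vartheta$ is not symmetric, there exist $C,\kappa>0$ such that
$\beta_\vartheta(R)\le CR^{-\kappa}$ for all $R\ge1$.
\item If $\vartheta$ is symmetric, then $\inf_R\beta_\vartheta(R)>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
A channel which does not depend on $x$ is symmetric, and (ii) then reduces to the
lack of mixing of $X$. By (i), any asymmetric channel, however noisy, makes $X$
conditionally mixing.
\end{remark}

\subsection{Examples}

\begin{example}\label{xmpl:sv}
In the model (\ref{eq:sv}), let $Z_0$ have a density. The law of $sZ_0$
determines $s>0$. Hence $\vartheta$ is symmetric if and only if
$\sigma(\mu+\cdot)$ is even almost everywhere. This never happens if $\sigma$ is
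monotone and not constant. If $\sigma(x)=1+x^2$, it happens only for $\mu=0$.
\end{example}

\begin{example}\label{xmpl:counts}
The observations may be discrete. There is no symmetric parameter if $Y_t$ is
conditionally Poisson with mean $\rme^{X_t}$, or if $Y_t$ is the sign of $X_t$.
\end{example}

\section{Estimation}
\label{sec:estimation}

We observe $Y_1,\dots,Y_n$. The log-likelihood is
\[
 l_n(\vartheta)=\log\int_{\mathbb R^n}\prod_{t=1}^ng_\theta(x_t,Y_t)\;
 \cN(\mu\one,T_n(f_\theta))(\rmd\mathbf x)\;.
\]
We need the channel to be smooth in the parameter. The following condition is
automatic when the channel is known.

\begin{hypothesis}\label{hypo:g}
The set $\{g_\theta>0\}$ does not depend on $\theta$. On this set,
$\theta\mapsto\log g_\theta(x,y)$ is twice continuously differentiable, and its
first and second derivatives are bounded by a function $\bar g(x,y)$. For each
$p\geq1$ there is $C_p$ such that, for all $x$,
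\[
 \sup_\theta\int\bar g^p(x,y)g_\theta(x,y)\,\nu(\rmd y)\le C_p\rme^{C_p|x|}\;.
\]
\end{hypothesis}

Let $r_n^2(\theta)=\one'T_n(f_\theta)^{-1}\one$. This is the inverse of the
variance of the best linear unbiased estimator of $\mu$ based on
$X_1,\dots,X_n$. By \cite{Adenstedt}, with $d=d(\theta)$ and $\mathrm B$ the beta
function,
\begin{equation}\label{eq:rn}
 r_n^2(\theta)\sim\frac{\mathrm B(1-d,1-d)}{\Gamma(1-2d)f_\theta^*(0)}\;n^{1-2d}\;.
\end{equation}
We fix a true value $\vartheta_0=(\mu_0,\theta_0)$ in the interior of $\Theta$,
and set
\[
 r_n=r_n(\theta_0)\;,\quad \Gamma_n=\diag(r_n,\sqrt n,\dots,\sqrt n)\;,\quad
 N_n=r_n^{-1}\one'T_n(f_{\theta_0})^{-1}(\bX_{[1,n]}-\mu_0\one)\;.
\]
The variable $N_n$ is standard Gaussian. The score of $Y_1,\dots,Y_n$ is the
conditional expectation given $\cY_n$ of the score of $(X_t,Y_t)_{1\le t\le n}$,
and its covariance matrix is the Fisher information. We denote by $\Delta_n$ the
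score of $Y_1,\dots,Y_n$ at $\vartheta_0$ multiplied by $\Gamma_n^{-1}$.

\subsection{General result: local asymptotic normality}

\begin{theorem}\label{theo:lan}
Let Assumptions~\ref{hypo:f} and~\ref{hypo:g} hold, and assume that $\vartheta_0$
is not symmetric. Then the $\theta$-block of the Fisher information, divided by
$n$, converges to a matrix $\cI$. Let $\cJ=\diag(1,\cI)$. Under
$\pr_{\vartheta_0}$, $\Delta_n\to_d\cN(0,\cJ)$, the first coordinate of
$\Delta_n$ is $N_n+o_P(1)$, and for every sequence $u_n\to u$,
\begin{equation}\label{eq:lan}
 l_n(\vartheta_0+\Gamma_n^{-1}u_n)-l_n(\vartheta_0)
 =u'\Delta_n-\tfrac12u'\cJ u+o_P(1)\;.
\end{equation}
The matrix $\cI$ is nonsingular if and only if the Fisher information of
$Y_1,\dots,Y_n$ for the whole parameter $\vartheta$ is nonsingular at
$\vartheta_0$ for some $n$.
\end{theorem}

\begin{remark}
The entry $1$ in $\cJ$ means that asymptotically no information on $\mu$ is lost
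in the channel. At a symmetric parameter the score for $\mu$ vanishes for all
$n$, by Lemma~\ref{lem:rank}. So the conclusion holds exactly at the asymmetric
parameters. We do not determine the limit experiment at symmetric parameters.
\end{remark}

\subsection{General result: maximum likelihood}

\begin{hypothesis}\label{hypo:ident}
For $\vartheta\ne\vartheta_0$, the laws of $\{Y_t\}$ under $\pr_\vartheta$ and
$\pr_{\vartheta_0}$ differ. For some $n$, the Fisher information of
$Y_1,\dots,Y_n$ is nonsingular at $\vartheta_0$.
\end{hypothesis}

The first condition is needed for consistent estimation. The second implies that
$\vartheta_0$ is not symmetric, and is needed for $\cJ$ to be invertible.

\begin{theorem}\label{theo:mle}
Let Assumptions~\ref{hypo:f}, \ref{hypo:g} and~\ref{hypo:ident} hold, and let
$\hat\vartheta_n=(\hat\mu_n,\hat\theta_n)$ maximize $l_n$ over $\Theta$. Under
$\pr_{\vartheta_0}$ the following hold.
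\begin{enumerate}[(i)]
\item $\Gamma_n(\hat\vartheta_n-\vartheta_0)=\cJ^{-1}\Delta_n+o_P(1)$. Moreover,
with convergence of all moments,
\[
 \big(r_n(\hat\mu_n-\mu_0),\ \sqrt n(\hat\theta_n-\theta_0)\big)
 \to_d\cN\big(0,\diag(1,\cI^{-1})\big)\;.
\]
\item $2\{l_n(\hat\vartheta_n)-l_n(\vartheta_0)\}\to_d\chi^2_{k+1}$.
\item For a prior with a continuous positive density on $\Theta$, the total
variation distance between the posterior law of
$\Gamma_n(\vartheta-\hat\vartheta_n)$ and $\cN(0,\cJ^{-1})$ tends to zero in
probability.
\end{enumerate}
\end{theorem}

By (\ref{eq:lan}) and (i), $\hat\vartheta_n$ is regular and attains the bound of
the convolution theorem \citep[Chapter~8]{vdV}. This is what we mean by
efficiency. Part (ii) gives confidence regions which require no threshold, no
block length and no knowledge of the rates.

\subsection{Examples}

In this section the spectral density depends only on a subvector $\eta$ of
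$\theta$. We suppose that Assumption~\ref{hypo:f} holds, that $\eta\mapsto f_\eta$
is one-to-one, and that its partial derivatives at $\eta_0$ are linearly
independent functions of $\lambda$.

\subsubsection{Example~\ref{xmpl:sv} continued}

Let $Z_0$ have the Student distribution with $\alpha>0$ degrees of freedom, and
let $\theta=(\alpha,\eta)$. Write $\Psi_\vartheta$ for the distribution function
(\ref{eq:Psi}).

\begin{corollary}\label{coro:sv}
Let $\sigma$ be a known one-to-one Borel function with
$|\log\sigma(x)|\le C(1+|x|)$. Then Theorems~\ref{theo:lan} and~\ref{theo:mle}
apply. In particular, $\alpha$ and $d$ are estimated efficiently at the rate
$\sqrt n$. The estimator $\Psi_{\hat\vartheta_n}$ is efficient, and
\[
 \sup_y\big|r_n\{\Psi_{\hat\vartheta_n}(y)-\Psi_{\vartheta_0}(y)\}
 -N_n\,\partial_\mu\Psi_{\vartheta_0}(y)\big|\to_P0\;.
\]
If $\sigma=\exp$, then $\partial_\mu\Psi_{\vartheta_0}\not\equiv0$, and
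$\Psi_\vartheta$ is the distribution function of $AY_0$, where
$A=\exp\{\alpha\sum_{i=1}^h\gamma_\theta(m-i)\}$. The plug-in estimator of $A$ is
asymptotically normal and efficient at the rate $\sqrt n$.
\end{corollary}

For $\sigma=\exp$, the long memory rate $n^{1/2-d}$ found by \cite{KS} is
therefore optimal even in a parametric model. Maximum likelihood attains it for
every $h$, with the variance of a statistician who knows $\theta$ and observes the
volatility. The slow rate comes only from the overall scale of the returns. It
does not affect the factor $A$ by which extremes amplify future returns.

\subsubsection{Example~\ref{xmpl:counts} continued}

In the Poisson model take $\theta=\eta$. The logarithms of $\esp[Y_0]$,
$\esp[Y_0(Y_0-1)]$ and $\esp[Y_0Y_t]$, $t\geq1$, are $\mu+\gamma_\theta(0)/2$,
$2\mu+2\gamma_\theta(0)$ and $2\mu+\gamma_\theta(0)+\gamma_\theta(t)$. They
determine $\mu$ and $\gamma_\theta$ linearly. Hence Assumption~\ref{hypo:ident}
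holds and Theorem~\ref{theo:mle} applies.

\section{Proofs}
\label{sec:proofs}

In the proofs of Lemma~\ref{lem:rank} and Theorem~\ref{theo:mixing} the parameter
is fixed. We drop it from the notation, and translate $X$ and the channel so that
$\mu=0$.

\begin{proof}[Proof of Lemma~\ref{lem:rank}]
In the symmetric case $(-X,Y)$ and $(X,Y)$ have the same law. Since
$\partial_\mu e_\phi$ is the expectation of $\phi_0$ times a linear function of
$X$, it vanishes.

Otherwise, there is a set $B$ such that
$G(x)=\pr(Y_0\in B\mid X_0=x)-\pr(Y_0\in B)$ is not almost everywhere even. Let
$c_l$ be the $l$-th derivative at $0$ of $z\mapsto\esp[G(X_0+z)]$. Up to positive
factors these are the Hermite coefficients of $G$, and $c_0=0$. Let $\tau$ be the
smallest $l$ with $c_l\ne0$, and let $j$ be the smallest odd $l$ with $c_l\neq0$.
For a large integer $L$ take
\[
 \phi=\prod_{i=1}^j\big(\one_{\{Y_{iL}\in B\}}-\pr(Y_0\in B)\big)\;.
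\]
Then $\partial_\mu e_\phi$ is a function of the covariances
$\rho_{ii'}=\gamma((i'-i)L)$, $i<i'$. This function does not depend on $L$ and is
smooth near $0$. Differentiating a Gaussian density with respect to $\rho_{ii'}$
amounts to differentiating it with respect to the $i$-th and $i'$-th means. So
the Taylor coefficient of $\prod\rho_{ii'}^{n_{ii'}}$ is
\[
 \frac1{\prod n_{ii'}!}\sum_{i=1}^jc_{\deg(i)+1}\prod_{i'\ne i}c_{\deg(i')}\;,
\]
where the degrees are those of the multigraph with $n_{ii'}$ edges between $i$
and $i'$.

If there are $E$ edges, the indices in each product add up to $2E+1$. In a
nonzero product they are all at least $\tau$, and one of them is odd, hence at
least $j$. Thus $E\ge E_0$, where $2E_0+1=j+(j-1)\tau$. When $E=E_0$, every
nonzero product equals $c_jc_\tau^{j-1}$. Such a product does occur: join one
vertex to each of the $j-1$ others, split the latter into pairs, and put $\tau-1$
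edges in each pair. By (\ref{eq:cov}), the $\rho_{ii'}$ are positive and of exact
order $L^{2d-1}$ for large $L$. The terms of degree $E_0$ therefore have the same
sign and dominate the Taylor remainder. Hence $\partial_\mu e_\phi\ne0$ for large
$L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:mixing}]
(ii) Take $I=[1,R]$ and $\Lambda=(-R,2R]$. Let $F$ and $F'$ be the signs of
$\sum_{t\in I}X_t$ and $\sum_{2R<t\le3R}X_t$. By symmetry
$\esp[F\mid\bY_\Lambda]=0$, so $\esp[FF']\le2\beta(R)$. By (\ref{eq:cov}) the
correlation of the two Gaussian sums has a positive limit, and so does
$\esp[FF']$. Since $\beta$ is nonincreasing, (ii) follows.

(i) By Lemma~\ref{lem:rank} we can fix a local function $\phi$ with
$\partial_\mu e_\phi=1$. Fix also $0<\kappa_1<\min(d,1/2-d)$.
Lemma~\ref{lem:moments} with $q=2$ gives, for all complex numbers $|z_t|\le1$,
\begin{equation}\label{eq:reduction}
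 \Big\|\sum_{t=1}^Lz_t(\phi_t-e_\phi-X_t)\Big\|_2\le CL^{1/2+d-\kappa_1}\;.
\end{equation}

Let $I$ and $\Lambda$ be as in the definition of $\beta(R)$. We may assume that
$R$ is large. No constant below depends on $I$ or $\Lambda$. Let $X'$ be such that
the sequences $X$ and $X'$ are conditionally i.i.d. given $\bY_\Lambda$, and put
$D=X-X'$. We must bound the total variation distance between the laws of
\begin{equation}\label{eq:two-laws}
 (\bY_\Lambda,\bX_{\Lambda^c},\bX_I)\quad\text{and}\quad
 (\bY_\Lambda,\bX_{\Lambda^c},\bX'_I)\;.
\end{equation}

Let $M=\lfloor R/3\rfloor$. The indices $r,r'$ will range over
$\{M+1,\dots,2M\}$. Let $I_r$ be the interval $I$ enlarged by $r$ points on each
side. Let $\tau_r$ be the map which exchanges $X$ and $X'$ on $I_r$ and leaves
everything else unchanged. It is an involution, and it maps the first vector in
(\ref{eq:two-laws}) to the second. Let $a_t$ be the Fourier coefficients of $1/f$,
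which are summable by (\ref{eq:dyadic}). Define
\[
 H_{r,r'}=\sum_{s\in I_{r\wedge r'}}\ \sum_{t\notin I_{r\vee r'}}a_{s-t}D_sD_t\;,
 \quad H_r=H_{r,r}\;,\quad w_r=1\wedge\rme^{H_r}\;,\quad W=\sum_rw_r\;.
\]
We use three claims, which are proved below.

\begin{claim}\label{claim:swap}
For every nonnegative function $F$ of $(X,X',\bY_\Lambda)$,
$\esp[w_r\,F\circ\tau_r]=\esp[w_rF]$.
\end{claim}

\begin{claim}\label{claim:energy}
$\esp|H_{r,r'}|\le C(1+|r-r'|)^{-\kappa_1}$.
\end{claim}

\begin{claim}\label{claim:W}
For each $\epsilon>0$ there exist $C,\kappa_2>0$ such that
$\pr(W<M^{1-\epsilon})\le CM^{-\kappa_2}$.
\end{claim}

Let $F$ be a function of the first vector in (\ref{eq:two-laws}) with values in
$[0,1]$, and let $F'$ be the same function of the second. Then $F'=F\circ\tau_r$
for all $r$. Applying Claim~\ref{claim:swap} to $F/(W\circ\tau_r)$, we get
\[
 \esp[F']=\sum_r\esp\Big[\frac{w_r}W\,F\circ\tau_r\Big]=\esp[F\,\Xi]\;,
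 \qquad\Xi=\sum_r\frac{w_r}{W\circ\tau_r}\;.
\]
The distance to be bounded is thus at most $\esp[(1-\Xi)_+]$.

The map $\tau_r$ changes the sign of $D$ on $I_r$, so
$H_{r'}\circ\tau_r=H_{r'}-2H_{r,r'}$. Since $x\mapsto1\wedge\rme^x$ is
1-Lipschitz, $W\circ\tau_r\le W+2\sum_{r'}|H_{r,r'}|$. By the Cauchy--Schwarz
inequality and $w_r\le1$,
\[
 \Xi\ge\frac{W^2}{\sum_rw_r\,W\circ\tau_r}
 \ge\frac{W^2}{W^2+2\sum_{r,r'}|H_{r,r'}|}
 \ge1-\frac2{W^2}\sum_{r,r'}|H_{r,r'}|\;.
\]
Claims~\ref{claim:energy} and~\ref{claim:W} now give
$\esp[(1-\Xi)_+]\le CM^{-\kappa_2}+CM^{2\epsilon-\kappa_1}$. We conclude by taking
$\epsilon=\kappa_1/4$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:swap}]
The Gaussian variables $h_s=\sum_ta_{s-t}X_t$ satisfy
$\esp[h_sX_t]=\one_{\{s=t\}}$ and $\esp[h_sh_t]=a_{s-t}$. So $(h_s)_{s\in\Lambda}$
is independent of $\bX_{\Lambda^c}$, and has the positive definite covariance
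matrix $(a_{s-t})_{s,t\in\Lambda}$. Solving for $\bX_\Lambda$, we see that its
density given $\bX_{\Lambda^c}$ is proportional to $\rme^{-U(x)}$, where
\[
 U(x)=\frac12\sum_{s,t\in\Lambda}a_{s-t}x_sx_t
 +\sum_{s\in\Lambda}\sum_{t\notin\Lambda}a_{s-t}x_sx_t\;.
\]
Under $\tau_r$, the sum $U(X)+U(X')$ changes by
\[
 \sum_{s\in I_r}\sum_{t\notin I_r}a_{s-t}(X'_sX_t+X_sX'_t-X_sX_t-X'_sX'_t)=-H_r\;.
\]
Let $P_X$ be the law of $X$ and let $p$ be the density of $\bY_\Lambda$. With
respect to $P_X\otimes P_X\otimes\nu^{\otimes\Lambda}$, the triple
$(X,X',\bY_\Lambda)$ has density
\[
 \one_{\{p(\mathbf y)>0\}}\,p(\mathbf y)^{-1}\prod_{t\in\Lambda}g(x_t,y_t)g(x'_t,y_t)\;,
\]
which is invariant under $\tau_r$. Hence
$\esp[F\circ\tau_r]=\esp[F\rme^{H_r}]$ for all $F\ge0$. Apply this to
$(w_r\circ\tau_r)F$. Since $H_r\circ\tau_r=-H_r$, we have
$(w_r\circ\tau_r)\rme^{H_r}=w_r$, and the claim follows.
\end{proof}

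\begin{proof}[Proof of Claim~\ref{claim:energy}]
Write $1/f=\sum_{j\ge0}b_j$ as in (\ref{eq:dyadic}). Let $H^j_{r,r'}$ be defined
like $H_{r,r'}$, with $\hat b_j$ in place of $a$. The series $\sum b_j$ converges
uniformly, so $\sum_{j}\sum_t\hat b_j(s-t)D_t$ converges in $L^2$ to
$\sum_ta_{s-t}D_t$ for each $s$. As the intervals are finite, it follows that
$H_{r,r'}=\sum_jH^j_{r,r'}$ in $L^1$. Since $b_j$ has degree at most $2^j$,
$H^j_{r,r'}=0$ when $2^j\le|r-r'|$.

Consider the terms of $H^j_{r,r'}$ with $t$ to the right of $I_{r\vee r'}$. We
may restrict $s$ to the set $J$ of the last $2^j$ points of $I_{r\wedge r'}$, or
all its points if there are fewer. We may restrict $t$ to the set $J'$ of the
first $2^j$ points after $I_{r\vee r'}$. The sum of these terms is then
\begin{equation}\label{eq:cut}
 \frac1{2\pi}\int_{-\pi}^\pi b_j(\lambda)
 \Big(\sum_{s\in J}D_s\rme^{\rmi s\lambda}\Big)
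 \Big(\sum_{t\in J'}D_t\rme^{-\rmi t\lambda}\Big)\,\rmd\lambda\;.
\end{equation}
Both $X$ and $X'$ have law $P_X$, so by (\ref{eq:cov}) the second sum has $L^2$
norm at most $C2^{j(1/2+d)}$. For $s\in J$ and large $R$, $\phi_s$ is a function
of $\bY_\Lambda$, and
\[
 D_s=(\phi_s-e_\phi-X'_s)-(\phi_s-e_\phi-X_s)\;.
\]
The pairs $(X,\bY_\Lambda)$ and $(X',\bY_\Lambda)$ have the same law. By
(\ref{eq:reduction}), the first sum in (\ref{eq:cut}) has $L^2$ norm at most
$C2^{j(1/2+d-\kappa_1)}$. The terms with $t$ on the left are treated in the same
way. Since $\int|b_j|\le C2^{-j(1+2d)}$, we obtain
\begin{equation}\label{eq:scale}
 \esp|H^j_{r,r'}|\le C2^{-j\kappa_1}\;.
\end{equation}
It remains to sum over the $j$ such that $2^j>|r-r'|$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:W}]
By Jensen's inequality, $W\ge M\exp(-M^{-1}\sum_r|H_r|)$. Let
$j_0=\lfloor\delta\log M\rfloor$ with $0<\delta\le1/2$, so that
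$2^{j_0}\le\sqrt M$. By (\ref{eq:scale}),
$M^{-1}\sum_r\sum_{j>j_0}|H^j_{r,r}|\le1$ outside an event of probability at most
$C2^{-j_0\kappa_1}$.

For the remaining scales, define for $c\in\mathbb Z$
\[
 G_c(X)=\sum_{j\le j_0}\int_{-\pi}^\pi|b_j(\lambda)|\Big\{
 \Big|\sum_{c-2^j<s\le c}X_s\rme^{\rmi s\lambda}\Big|^2
 +\Big|\sum_{c<t\le c+2^j}X_t\rme^{\rmi t\lambda}\Big|^2\Big\}\,\rmd\lambda\;.
\]
If $I_r=(c,c']$, then by (\ref{eq:cut})
\[
 \sum_{j\le j_0}|H^j_{r,r}|\le G_c(X)+G_{c'}(X)+G_c(X')+G_{c'}(X')\;.
\]
The sequence $\{G_c(X)\}$ is stationary, and each term depends on $2^{j_0+1}$
consecutive variables. By (\ref{eq:cov}) and (\ref{eq:dyadic}),
$\|G_c(X)\|_2\le C_0(j_0+1)$, where $C_0$ does not depend on $\delta$. By
(\ref{eq:maxcorr}), the average of $M$ consecutive terms has variance at most
$C(j_0+1)^2M^{-(1-2d)/2}$. Chebyshev's inequality therefore shows that
\[
 M^{-1}\sum_r|H_r|\le4C_0(j_0+1)+2
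\]
outside an event whose probability is at most a constant times a negative power
of $M$. Choose $\delta$ such that $4C_0\delta<\epsilon$.
\end{proof}

We turn to the likelihood. From now on, expectations without a subscript are
under $\pr_{\vartheta_0}$. For $u=(u_0,v)\in\Gamma_n(\Theta-\vartheta_0)$, let
$\cL_n(u)$ be the likelihood ratio of $\vartheta_0+\Gamma_n^{-1}u$ to
$\vartheta_0$ for $Y_1,\dots,Y_n$. Let $\cL_n^c(u)$ be the same ratio for the
complete data $(X_t,Y_t)_{1\le t\le n}$. The complete data laws are mutually
absolutely continuous, so
\begin{equation}\label{eq:projection}
 \cL_n(u)=\esp[\cL_n^c(u)\mid\cY_n]\;.
\end{equation}
\cite{LeCamYang} used this identity to transfer local asymptotic normality in
the case of independent observations. Let $S_n$ be the complete data score for
$\theta$, and let $\Delta_n^c=(N_n,S_n/\sqrt n)$. Then
$\Delta_n=\esp[\Delta_n^c\mid\cY_n]$.

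By Assumption~\ref{hypo:g} and Scheff\'e's lemma, $\theta\mapsto g_\theta(x,\cdot)$
is twice continuously differentiable in $L^1(\nu)$, with derivatives of norm at
most $C\rme^{C|x|}$. We may thus differentiate under the integral sign. In
particular, for a local function $\phi$, each $\partial_\mu^je_\phi$ is
continuously differentiable in $\vartheta$, and the gradient of $e_\phi$ is the
covariance of $\phi$ with the score.

\begin{proof}[Proof of Theorem~\ref{theo:lan}]
We again postpone the proofs of three claims.

\begin{claim}\label{claim:clt}
There is a matrix $V$ such that, for all $v\in\mathbb R^k$,
$n^{-1}\esp[\var(v'S_n\mid\cY_n)]\to v'Vv$ and
\[
 \esp\big[\exp\{\rmi v'(S_n-\esp[S_n\mid\cY_n])/\sqrt n\}\mid\cY_n\big]
 \to_P\rme^{-v'Vv/2}\;.
\]
\end{claim}

\begin{claim}\label{claim:mean}
$\|N_n-\esp[N_n\mid\cY_n]\|_2\to0$.
\end{claim}

\begin{claim}\label{claim:dual}
Suppose that the Fisher information is nonsingular at $\vartheta_0$ for some $n$.
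Then for every $Q$ there is a local function $\phi$ with values in $\mathbb R^k$
such that $\partial_\theta e_\phi(\vartheta_0)$ is the identity matrix and
$\partial_\mu^je_\phi(\vartheta_0)=0$ for $1\le j\le Q$.
\end{claim}

Let $\cI^c$ and $\cJ^c=\diag(1,\cI^c)$ be as in Lemma~\ref{lem:complete}. By
Claim~\ref{claim:clt}, the covariance matrix of $\esp[S_n\mid\cY_n]/\sqrt n$
converges to $\cI=\cI^c-V$. By Claims~\ref{claim:clt} and~\ref{claim:mean}, the
conditional law of $\Delta_n^c-\Delta_n$ given $\cY_n$ converges weakly in
probability to $\cN(0,\diag(0,V))$. Therefore
\[
 \esp[\rme^{\rmi u'\Delta_n^c}]=\rme^{-v'Vv/2}\,\esp[\rme^{\rmi u'\Delta_n}]+o(1)\;.
\]
Since $\Delta_n^c\to_d\cN(0,\cJ^c)$, we get $\Delta_n\to_d\cN(0,\cJ)$.

By Lemma~\ref{lem:complete}, the variables $\cL_n^c(u_n)$ converge in law to a
variable with mean one. They have mean one themselves, so they are uniformly
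integrable. For $c>0$ the function $x\mapsto c\wedge\rme^x$ is bounded and
Lipschitz. The expansion in Lemma~\ref{lem:complete} and the conditional
convergence above thus yield
\[
 \esp[c\wedge\cL_n^c(u_n)\mid\cY_n]
 =\int c\wedge\exp\{u'\Delta_n+z-\tfrac12u'\cJ^cu\}\;\cN(0,v'Vv)(\rmd z)+o_P(1)\;.
\]
Let $c\to\infty$, using uniform integrability on the left and tightness of
$\Delta_n$ on the right. By (\ref{eq:projection}), this gives
$\cL_n(u_n)=\exp\{u'\Delta_n-u'\cJ u/2\}+o_P(1)$, which is (\ref{eq:lan}).

The sequence $\Delta_n$ is bounded in $L^4$, so its covariance matrix converges
to $\cJ$. If $\cI$ is nonsingular, so is the Fisher information for large $n$.
For the converse take $\phi$ from Claim~\ref{claim:dual}, with
$Q(1-2d(\theta_0))>1$. Lemma~\ref{lem:moments} with $q=Q$ gives
$\|\sum_{t=1}^{n-\ell}(\phi_t-e_\phi)\|_2\le C\sqrt n$. The covariance of
$\sum_{t=1}^{n-\ell}v'\phi_t$ with $\esp[v'S_n\mid\cY_n]$ equals $(n-\ell)|v|^2$.
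By the Cauchy--Schwarz inequality, $v'\cI v\ge|v|^2/C^2$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:clt}]
Let $\xi_t$ be a stationary sequence as in Lemma~\ref{lem:complete}(iii). For an
interval $\Lambda$, let $T(\Lambda)$ be the sum of the $\xi_t$ such that
$[t,t+\ell]\subset\Lambda$. It is enough to prove both convergences with
$T([1,n])$ in place of $v'S_n$, and some number $\omega$ in place of $v'Vv$.
Indeed, conditional expectation is a contraction of $L^2$, so both statements
pass to the limit in the approximation of Lemma~\ref{lem:complete}(iii). The
resulting limit is a quadratic form in $v$, as a limit of quadratic forms.

\emph{Localization.} Let $I\subset\Lambda$ be at distance at least $R$ from
$\Lambda^c$, and let $F$ be a function of $(\bX_I,\bY_\Lambda)$. Let $\mathcal G$
be a $\sigma$-field between those generated by $\bY_\Lambda$ and by
$(\bY_{\mathbb Z},\bX_{\Lambda^c})$. Then
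\begin{equation}\label{eq:local}
 \|\esp[F\mid\mathcal G]-\esp[F\mid\bY_\Lambda]\|_2\le C\|F\|_4\,\beta(R)^{1/4}\;.
\end{equation}
It suffices to check this for the largest $\mathcal G$. Given $\bX_{\Lambda^c}$,
the variables $\bY_{\Lambda^c}$ are independent of $(\bX_\Lambda,\bY_\Lambda)$ and
can be removed from the conditioning. If $\pi,\pi'$ are the two conditional laws
in the definition of $\beta$, H\"older's inequality gives
$|\pi F-\pi'F|\le(\pi|F|^4+\pi'|F|^4)^{1/4}(2\|\pi-\pi'\|_{TV})^{3/4}$. Squaring
and using the Cauchy--Schwarz inequality proves (\ref{eq:local}).

If $\Lambda$ has length $L$, remove $\lfloor\sqrt L\rfloor$ points at each end to
obtain $I$. Then $\|T(\Lambda)-T(I)\|_2\le CL^{1/4}$. By
Theorem~\ref{theo:mixing} and (\ref{eq:local}), there is $\kappa\in(0,1/4]$ such
that, for $n\ge L$,
\begin{align}
 \|\esp[T(\Lambda)\mid\mathcal G]-\esp[T(\Lambda)\mid\bY_\Lambda]\|_2
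 &\le CL^{1/2-\kappa}\;,\label{eq:local-mean}\\
 \|\esp[\rme^{\rmi T(\Lambda)/\sqrt n}\mid\mathcal G]
 -\esp[\rme^{\rmi T(\Lambda)/\sqrt n}\mid\bY_\Lambda]\|_2
 &\le CL^{-\kappa}\;.\label{eq:local-cf}
\end{align}

\emph{Convergence of the variance.} Put
$\tilde T(\Lambda)=T(\Lambda)-\esp[T(\Lambda)\mid\bY_\Lambda]$ and
$\omega_n=\|\tilde T([1,n])\|_2^2$. Split $[1,n+n']$ into intervals
$\Lambda,\Lambda'$ of lengths $n,n'$. By (\ref{eq:local-mean}),
\[
 \|\tilde T([1,n+n'])-\tilde T(\Lambda)-\tilde T(\Lambda')\|_2\le C(n+n')^{1/2-\kappa}\;.
\]
The variable $\tilde T(\Lambda')$ is a function of
$(\bY_{\mathbb Z},\bX_{\Lambda^c})$, so (\ref{eq:local-mean}) also gives
$|\esp[\tilde T(\Lambda)\tilde T(\Lambda')]|\le C(n+n')^{1-\kappa}$. Thus
$\omega_{n+n'}\le\omega_n+\omega_{n'}+C(n+n')^{1-\kappa}$. By \cite{dBE}, the
subadditive lemma remains true with a nondecreasing error $h(n+n')$ such that
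$\sum h(n)/n^2<\infty$. Hence $\omega_n/n$ has a finite limit $\omega$.

\emph{Conditional normality.} Fix $K$, and let $\Lambda_1,\dots,\Lambda_K$ be the
first $K$ consecutive subintervals of $[1,n]$ of length $L=\lfloor n/K\rfloor$.
The difference between $T([1,n])$ and $\sum_bT(\Lambda_b)$ is bounded in $L^2$.
Apply (\ref{eq:local-cf}) successively for $b=1,\dots,K$, with $\mathcal G$
generated by $\cY_n$ and $\bX_{\Lambda_b^c}$. Then center by means of
(\ref{eq:local-mean}). As $n\to\infty$, we obtain
\[
 \esp[\rme^{\rmi\tilde T([1,n])/\sqrt n}\mid\cY_n]
 =\prod_{b=1}^K\esp[\rme^{\rmi\tilde T(\Lambda_b)/\sqrt n}\mid\bY_{\Lambda_b}]+o_P(1)\;.
\]
Let $V_b=n^{-1}\var(T(\Lambda_b)\mid\bY_{\Lambda_b})$. Since
$\|T(\Lambda_b)\|_4\le C\sqrt L$, we have $\|V_b\|_2\le C/K$, and by Taylor's
formula the $b$-th factor is within $CK^{-3/2}$ of $\rme^{-V_b/2}$ in $L^1$. The
product is therefore within $CK^{-1/2}$ of $\exp(-\sum_bV_b/2)$. The sum
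$\sum_bV_b$ has mean $K\omega_L/n\to\omega$. By (\ref{eq:maxcorr}) its variance is
at most $CK^{2d-1}$. Let $n\to\infty$ and then $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:mean}]
Take $\mu_0=0$, and let $\phi$ be as in (\ref{eq:reduction}). Fix
$\delta\in(0,1/2)$ and put $K=\lfloor\delta n\rfloor$ and $n'=n-K-\ell$. Let $z_t$
be the weights of the best linear unbiased estimator of the mean based on
$X_1,\dots,X_{n'}$, extended by zero. Define $\bar z_t=K^{-1}\sum_{j=1}^Kz_{t-j}$.
These weights vanish outside $[1,n-\ell]$ and add up to one, and
$\var(\sum\bar z_tX_t)\le r_{n'}^{-2}$. The best linear unbiased estimator based
on $X_1,\dots,X_n$ is $N_n/r_n$, and it is uncorrelated with its difference from
any other linear unbiased estimator. By (\ref{eq:rn}),
\[
 \Big\|N_n-r_n\sum_t\bar z_tX_t\Big\|_2^2\le\frac{r_n^2}{r_{n'}^2}-1
 \to(1-\delta)^{2d-1}-1\;.
\]
Next, (\ref{eq:cs}) and (\ref{eq:christoffel}) give
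$|\bar z_t|\le CK^{-1}r_{n'}^{-1}K^{1/2-d}\le C_\delta/n$. By
(\ref{eq:reduction}),
\[
 r_n\Big\|\sum_t\bar z_t(\phi_t-e_\phi-X_t)\Big\|_2\le C_\delta n^{-\kappa_1}\;.
\]
The sum $\sum\bar z_t(\phi_t-e_\phi)$ is $\cY_n$-measurable and $\delta$ is
arbitrary, so the claim follows.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:dual}]
Consider the linear forms $\phi\mapsto\partial_{\theta_i}e_\phi(\vartheta_0)$,
$i\le k$, and $\phi\mapsto\partial_\mu^je_\phi(\vartheta_0)$, $1\le j\le Q$, on
the space of local functions. It suffices to show that they are linearly
independent. For $Q=1$ this is the hypothesis. A nontrivial relation must
therefore have the form
\[
 \partial_\mu^je_\phi=\sum_{1\le i<j}c_i\,\partial_\mu^ie_\phi+v'\partial_\theta e_\phi
 \quad\text{at $\vartheta_0$, for all }\phi\;,
\]
with $j\ge2$. Choose $\psi$ with $e_\psi(\vartheta_0)=0$ and
$\partial_\mu e_\psi(\vartheta_0)=1$, and take $\phi=\prod_{i=1}^j\psi_{iL}$ with
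$L$ large. Then $e_\phi(\vartheta)=F(\vartheta,\rho_L(\theta))$, where
$\rho_L(\theta)$ lists the covariances of $X$ between different blocks. The
function $F$ does not depend on $L$, and $F(\vartheta,0)=e_\psi(\vartheta)^j$. Its
first derivatives and all its derivatives in $\mu$ are continuous near
$(\vartheta_0,0)$. By the Riemann--Lebesgue lemma, $\rho_L(\theta_0)$ and
$\partial_\theta\rho_L(\theta_0)$ tend to zero as $L\to\infty$. So the relation
also holds for $e_\psi^j$. It then reads $j!=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:mle}]
We follow the method of \cite{IH}. Fix $p>2(k+1)$ and let $A_n=\cL_n^{1/p}$.

\begin{claim}\label{claim:increments}
The function $A_n$ is almost surely continuous, and
$\|A_n(u)-A_n(\tilde u)\|_p\le C(1+|u|+|\tilde u|)^2|u-\tilde u|$.
\end{claim}

\begin{claim}\label{claim:tests}
For every $N$ there is $C_N$ such that $\esp[\cL_n^{1/2}(u)]\le C_N(1+|u|)^{-N}$
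for all $n$ and $u$.
\end{claim}

For large $n$, divide $\Gamma_n(\Theta-\vartheta_0)$ into boxes with sides in
$[1,2]$. Let $B$ be one of them, with center $u_B$. By
Claim~\ref{claim:increments} and Kolmogorov's criterion, the H\"older seminorm
$[A_n]_B$ of order $1/2$ on $B$ has expectation at most $C(1+|u_B|)^2$. For
$0<\epsilon\le1$,
\[
 \sup_BA_n\le C\epsilon^{1/2}[A_n]_B+C\epsilon^{-k-1}\int_BA_n(u)\,\rmd u\;.
\]
We have $\esp[A_n]\le(\esp[\cL_n^{1/2}])^{2/p}$. Take for $\epsilon$ a large
negative power of $1+|u_B|$, and use Claim~\ref{claim:tests}. We obtain, for every
$N$ and all $M\geq1$,
\begin{equation}\label{eq:tails}
 \sum_{B:\,|u_B|\ge M}\esp\Big[\sup_BA_n\Big]\le C_NM^{-N}\;.
\end{equation}
Since $A_n(0)=1$, the sequence $\Gamma_n(\hat\vartheta_n-\vartheta_0)$ has bounded
moments of all orders.

On compact sets, the bound on the H\"older seminorms makes the expansion
(\ref{eq:lan}) uniform in $u$. The quadratic function in (\ref{eq:lan}) is
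strictly concave by Theorem~\ref{theo:lan}. Its maximum is
$\Delta_n'\cJ^{-1}\Delta_n/2$, attained at $\cJ^{-1}\Delta_n$. This proves (i)
and (ii).

Finally, the integral of $\cL_n$ over the boxes in (\ref{eq:tails}) is at most
$C(\sum_B\sup_BA_n)^p$. It is thus small in probability for large $M$, uniformly
in $n$. Hence $\cL_n(u)-\exp\{u'\Delta_n-u'\cJ u/2\}$ tends to zero in
$L^1(\rmd u)$, in probability. Multiplying by the prior density and normalizing
gives (iii).
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:increments}]
Let $A_n^c=(\cL_n^c)^{1/p}$ and $\vartheta=\vartheta_0+\Gamma_n^{-1}u$. By a
change of measure, $p\|\nabla A_n^c(u)\|_p$ is the norm in $L^p(\pr_\vartheta)$
of $\Gamma_n^{-1}$ times the complete data score at $\vartheta$. By
Lemma~\ref{lem:complete}(i), (\ref{eq:rn}) and (\ref{eq:christoffel}),
\[
 \|\nabla A_n^c(u)\|_p\le C\{1+r_n(\theta)/r_n\}\le Cn^{|d(\theta)-d(\theta_0)|}\;.
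\]
The right side is bounded if $|u|\le n^{1/4}$, and is at most
$C\sqrt n\le C|u|^2$ otherwise. So the stated bound holds for $A_n^c$. By
(\ref{eq:projection}), $A_n(u)$ is the $L^p$ norm of $A_n^c(u)$ for the
conditional law given $\cY_n$. The bound passes to $A_n$ by Minkowski's
inequality. For fixed $n$, Kolmogorov's criterion gives
$\esp[\sup_u\cL_n^c(u)]<\infty$, so $\cL_n$ is continuous by dominated
convergence.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:tests}]
We may assume that $n$ and $|u|$ are large. Note that $|u|\le C\sqrt n$. Let
$\vartheta=\vartheta_0+\Gamma_n^{-1}u$. For a vector valued local function
$\phi$, let $\bar\phi$ be the average of $\phi_1,\dots,\phi_{n-\ell}$. Put
$s=|e_\phi(\vartheta)-e_\phi(\vartheta_0)|$, and let $t_{p'}$ bound the $L^{p'}$
norm of the centered variable $\bar\phi$ under both parameters. Splitting
according to the event $\{|\bar\phi-e_\phi(\vartheta_0)|\ge s/2\}$, and using the
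Cauchy--Schwarz and Markov inequalities, we get
\[
 \esp[\cL_n^{1/2}(u)]\le2(2t_{p'}/s)^{p'/2}\;.
\]
Let $\kappa_0=1/2-\max_\Theta d$. It is enough to find $\phi$ such that
$t_{p'}/s\le C_{p'}|u|^{-\kappa_0}$ for every $p'$.

There is a vector valued local function $\phi$ such that
$|e_\phi(\vartheta)-e_\phi(\vartheta_0)|\ge|\vartheta-\vartheta_0|$ on $\Theta$.
Near $\vartheta_0$ this follows from the nonsingularity of the Fisher
information. Elsewhere it follows from identifiability and compactness, after
adding finitely many coordinates and rescaling. For this function,
Lemma~\ref{lem:moments} gives $t_{p'}\le Cn^{\max(d(\theta),d(\theta_0))-1/2}$. If
$|\vartheta-\vartheta_0|\ge n^{-\kappa_0/2}$, then
$t_{p'}/s\le Cn^{-\kappa_0/2}\le C|u|^{-\kappa_0}$.

Suppose now that $|\vartheta-\vartheta_0|<n^{-\kappa_0/2}$. Then
$n^{|d(\theta)-d(\theta_0)|}$ is bounded, and so $t_{p'}\le C/r_n$. If
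$|u_0|\ge|v|$, we get $t_{p'}/s\le C/|u_0|\le C/|u|$.

If $|u_0|<|v|$, we use the function $\phi$ of Claim~\ref{claim:dual} instead.
Choose $q$ with $2q\kappa_0>1$, and then $Q$ with $(Q-q)\kappa_0\ge2$. By Taylor's
formula in $\mu$,
\[
 e_\phi(\mu,\theta_0)-e_\phi(\vartheta_0)=O(1/n)\;,\qquad
 \partial_\mu^je_\phi(\mu,\theta_0)=O(1/n)\;,\quad1\le j<q\;.
\]
Since $|\theta-\theta_0|=|v|/\sqrt n\ge1/\sqrt n$, it follows that
$s\ge|\theta-\theta_0|/2$ and $|\partial_\mu^je_\phi(\vartheta)|\le C|\theta-\theta_0|$
for $1\le j<q$. Lemma~\ref{lem:moments} now gives
$t_{p'}\le C(|\theta-\theta_0|n^{-\kappa_0}+n^{-1/2})$. Hence
$t_{p'}/s\le C(n^{-\kappa_0}+1/|v|)\le C|u|^{-\kappa_0}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:sv}]
Assumption~\ref{hypo:g} holds with $\bar g(x,y)=C\{1+\log(1+y^2/\sigma^2(x))\}$.
For complex $z$ with real part in $[0,\alpha)$, let
\[
 M_\alpha(z)=\esp|Z_0|^z
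 =\frac{\alpha^{z/2}\,\Gamma((1+z)/2)\,\Gamma((\alpha-z)/2)}{\sqrt\pi\,\Gamma(\alpha/2)}\ne0\;.
\]
For $t\ge1$ and two such numbers $z,z'$,
\begin{equation}\label{eq:mellin}
 \esp_\vartheta[|Y_0|^z|Y_t|^{z'}]
 =M_\alpha(z)M_\alpha(z')\,\esp_\vartheta[\sigma^z(X_0)\sigma^{z'}(X_t)]\;.
\end{equation}
The law of $\{Y_t\}$ determines $\alpha$, which is the supremum of the orders of
the finite moments. Taking $z,z'$ imaginary, we see that it also determines the
law of $(\sigma(X_0),\sigma(X_t))$, and hence $\mu$ and $\eta$.

Suppose that the score in a direction $u$ vanishes for all $n$. Then the
derivative of (\ref{eq:mellin}) in this direction is zero; differentiation is
allowed because the score has all moments. Take $z'=0$ and let $z\uparrow\alpha$.
The derivative $\partial_\alpha\log M_\alpha(z)$ diverges, whereas the gradient of
$\log\esp_\vartheta[\sigma^z(X_0)]$ stays bounded. So the $\alpha$-coordinate of
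$u$ is zero. Taking $z,z'$ imaginary, we see that the derivative of the law of
$(X_0,X_t)$ in the direction $u$ vanishes for all $t$. Hence $u=0$. The kernels of
the Fisher information matrices decrease with $n$, so
Assumption~\ref{hypo:ident} holds.

As a function of $\alpha$, $\mu$ and the covariance matrix of
$(X_1,\dots,X_h,X_m)$, the ratio (\ref{eq:Psi}) has second derivatives which are
locally bounded, uniformly in $y$. The expansion and the efficiency follow from
Theorem~\ref{theo:mle}, the delta method and $r_n=o(\sqrt n)$.

If $\sigma=\exp$, weighting the Gaussian law by $\exp(\alpha\sum_{i\le h}X_i)$
shifts $X_m$ by $\log A$. Thus $\Psi_\vartheta$ is the distribution function of
$AY_0$, for which $\rme^\mu$ is a scale parameter. In particular
$\partial_\mu\Psi_\vartheta\not\equiv0$. Since $A$ depends only on $\theta$, the
last statement follows from the delta method.
\end{proof}

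\appendix
\begin{center}\Large\bf Appendix\end{center}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\section{Inequalities for long memory Gaussian sequences}

Let Assumption~\ref{hypo:f} hold, and write $f=f_\theta$ and $d=d(\theta)$. The
Fourier coefficients of $f^*$ are $O(t^{-2})$, and $\gamma_\theta$ is their
convolution with the ARFIMA$(0,d,0)$ covariances. Hence, with $c_\theta>0$ and
with $C$ independent of $\theta$,
\begin{equation}\label{eq:cov}
 \gamma_\theta(t)\sim c_\theta t^{2d-1}\quad(t\to\infty)\;,\qquad
 |\gamma_\theta(t)|\le C(1+|t|)^{2d-1}\;.
\end{equation}

When $f^*$ is bounded away from zero and has Fourier coefficients $O(t^{-2})$,
\citet[Theorem~3.2]{BT} bound the canonical correlation between $\bX_{[1,L]}$ and
$\bX_{[t+1,t+L]}$ by $C(L/t)^{1-2d}$. For Gaussian vectors this is also the
maximal correlation \citep{KR}. So, for square integrable functions $F,F'$ of
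these two blocks,
\begin{equation}\label{eq:maxcorr}
 |\mathrm{cov}(F,F')|\le C(L/t)^{1-2d}\|F\|_2\|F'\|_2\;.
\end{equation}
By conditioning on $X$, the same bound holds for disjoint blocks of $\{Y_t\}$.

Next, there are trigonometric polynomials $b_j$ of degree at most $2^j$ such that
\begin{equation}\label{eq:dyadic}
 1/f=\sum_{j\ge0}b_j\ \text{ uniformly}\;,\qquad
 \int_{-\pi}^\pi|b_j|\le C2^{-j(1+2d)}\;.
\end{equation}
Indeed, $h=1/f$ satisfies $|h(\lambda)|\le C|\lambda|^{2d}$ and
$|h''(\lambda)|\le C|\lambda|^{2d-2}$. Splitting the integral at $|\lambda|=2|x|$
gives $\int|h(\lambda+x)-2h(\lambda)+h(\lambda-x)|\,\rmd\lambda\le C|x|^{1+2d}$.
Let $h_L$ be the convolution of $h$ with a Jackson kernel of degree at most $L$.
This kernel is an even probability density with second moment $O(L^{-2})$. So
$h_L\to h$ uniformly and $\int|h_L-h|\le CL^{-1-2d}$. Take $b_0=h_1$ and
$b_j=h_{2^j}-h_{2^{j-1}}$. It follows from (\ref{eq:dyadic}) that the Fourier
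coefficients of $1/f$ are $O(|t|^{-1-2d})$.

The Cauchy--Schwarz inequality in the frequency domain gives, for
$\mathbf x,\mathbf y\in\mathbb C^n$,
\begin{equation}\label{eq:cs}
 |\mathbf x^*\mathbf y|^2\le(\mathbf x^*T_n(f)\mathbf x)(\mathbf y^*T_n(1/f)\mathbf y)\;.
\end{equation}
Consequently, uniformly in $\theta$,
\begin{equation}\label{eq:christoffel}
 T_n(f)^{-1}\le T_n(1/f)\;,\qquad r_n^2(\theta)\le\one'T_n(1/f)\one\le Cn^{1-2d}\;.
\end{equation}

The next lemma is an $L^p$ form of the reduction principle; compare
\cite{Taqqu} and \cite{Arcones}. Let
$s_j^2=\sum_{s,t=1}^n(1+|s-t|)^{j(2d-1)}$. Then $\sqrt n\le s_j\le s_1\le Cn^{1/2+d}$,
and $s_j\le C\sqrt n$ if $j(1-2d)>1$.

\begin{lemma}\label{lem:moments}
Let $\phi$ be a local function, let $p\ge2$, and let $q\ge2$ be an integer. There
is $C$ such that, for all $n$, $\vartheta\in\Theta$, $c\in\{0,1\}$ and complex
numbers $|z_t|\le1$,
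\[
 \Big\|\sum_{t=1}^nz_t\{\phi_t-e_\phi-c(X_t-\mu)\}\Big\|_{L^p(\pr_\vartheta)}
 \le C\Big\{|\partial_\mu e_\phi-c|\,s_1
 +\sum_{j=2}^{q-1}|\partial_\mu^je_\phi|\,s_j+s_q\Big\}\;,
\]
where $e_\phi$ and its derivatives are evaluated at $\vartheta$.
\end{lemma}

\begin{proof}
We may assume that the $z_t$ are real. Choose $\delta>0$ with
$f_\theta\ge2\delta$ for all $\theta$. Write $X_t=\mu+U_t+U_t'$, where $U'$ is
Gaussian white noise with variance $\delta$, and $U$ is an independent Gaussian
sequence with spectral density $f-\delta$. Given $U$, the pairs $(U'_t,Y_t)$ are
independent, so the summands are $\ell$-dependent. Replacing the sum by its
conditional expectation given $U$ therefore costs at most $C\sqrt n$ in $L^p$.
This conditional expectation is
\[
 F=\sum_tz_t\{\psi(U_t,\dots,U_{t+\ell})-e_\phi-cU_t\}\;.
\]
Here $\psi$ is the convolution of a bounded function with a fixed Gaussian
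density. Its derivatives of each order are bounded uniformly in $\vartheta$, and
$\sum_{i_1,\dots,i_j}\esp_\vartheta[\partial_{i_1}\cdots\partial_{i_j}\psi]=\partial_\mu^je_\phi$.

Write $U_t=\langle\mathbf e_t,\zeta\rangle$ with $\zeta$ a standard Gaussian
vector. The inequality of \cite{Pisier} states that
$\|\Phi-\esp\Phi\|_p\le C_p\|\nabla\Phi\|_p$ for smooth Hilbert space valued
functions $\Phi$ of $\zeta$, where $\nabla\Phi$ carries the Hilbert--Schmidt
norm. Iterating it gives
\[
 \|F\|_p\le C\sum_{j=1}^{q-1}|\esp_\vartheta\nabla^jF|+C\|\nabla^qF\|_p\;.
\]
Apart from the term $-c\sum z_t\mathbf e_t$ when $j=1$,
\[
 \nabla^jF=\sum_tz_t\sum_{0\le i_1,\dots,i_j\le\ell}
 \partial_{i_1}\cdots\partial_{i_j}\psi(U_t,\dots,U_{t+\ell})\;
 \mathbf e_{t+i_1}\otimes\dots\otimes\mathbf e_{t+i_j}\;.
\]
By (\ref{eq:cov}), $|\nabla^qF|\le Cs_q$. In $\esp_\vartheta\nabla^jF$, replace
each $\mathbf e_{t+i}$ by $\mathbf e_t$. The result is
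$(\partial_\mu^je_\phi-c\one_{\{j=1\}})\sum_tz_t\mathbf e_t^{\otimes j}$, and the
last sum has norm at most $Cs_j$.

The error made is a bounded linear combination of sums $\sum_tz_t\mathbf v_t$,
where $\mathbf v_t$ is a tensor product with one factor
$\mathbf e_{t+i}-\mathbf e_t$. The Gram matrix of the vectors
$\mathbf e_{t+i}-\mathbf e_t$ is a Toeplitz matrix with the bounded symbol
$|\rme^{\rmi i\lambda}-1|^2(f-\delta)$. The Gram matrix of the $\mathbf v_t$ is
its entrywise product with a positive semidefinite matrix with bounded diagonal.
By Schur's inequality it has bounded operator norm. The error is thus at most
$C\sqrt n$.
\end{proof}

\section{The complete data model}

The Gaussian part of the following lemma is essentially known
\citep{Dahlhaus,CGLL}. We give a short proof under our assumptions.

\begin{lemma}\label{lem:complete}
Let Assumptions~\ref{hypo:f} and~\ref{hypo:g} hold.
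\begin{enumerate}[(i)]
\item For each $p$, the complete data score for $\theta$ at $\vartheta$ has norm
at most $C_p\sqrt n$ in $L^p(\pr_\vartheta)$, uniformly in $\vartheta$.
\item At $\vartheta_0$, the covariance matrix of $S_n/\sqrt n$ has a limit
$\cI^c$. With $\cJ^c=\diag(1,\cI^c)$, we have $\Delta_n^c\to_d\cN(0,\cJ^c)$, and
$\log\cL_n^c(u_n)=u'\Delta_n^c-u'\cJ^cu/2+o_P(1)$ whenever $u_n\to u$.
\item For all $v\in\mathbb R^k$ and $\epsilon>0$, there is a centered stationary
sequence of the form $\xi_t=\xi(\bX_{[t,t+\ell]},\bY_{[t,t+\ell]})$ such that
\[
 \Big\|\sum_{t=1}^n\xi_t\Big\|_4\le C\sqrt n\;,\qquad
 \limsup_{n\to\infty}\frac1{\sqrt n}\Big\|v'S_n-\sum_{t=1}^n\xi_t\Big\|_2\le\epsilon\;.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma=T_n(f)$ and $\zeta=\Sigma^{-1/2}(\bX_{[1,n]}-\mu\one)$. For a real
even function $h$, let $B(h)=\Sigma^{-1/2}T_n(h)\Sigma^{-1/2}$. With
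$\dot f=v'\partial_\theta f$,
\begin{equation}\label{eq:score}
 v'S_n=\tfrac12\{\zeta'B(\dot f)\zeta-\tr B(\dot f)\}
 +\sum_{t=1}^nv'\partial_\theta\log g_\theta(X_t,Y_t)\;.
\end{equation}

The eigenvalues of $B(h)$ have the form $(2\pi)^{-1}\int h|P_i|^2$, where
$P_1,\dots,P_n$ is an orthonormal basis, in $L^2(f\,\rmd\lambda/2\pi)$, of the
span of $\rme^{\rmi\lambda},\dots,\rme^{\rmi n\lambda}$. With
$\mathbf x=(\rme^{\rmi t\lambda})_{t\le n}$, (\ref{eq:christoffel}) gives
$\sum_i|P_i(\lambda)|^2=\mathbf x^*\Sigma^{-1}\mathbf x\le nF_n(\lambda)$. Here
$F_n$ is the Fej\'er mean of $1/f$, which is bounded and converges uniformly to
$1/f$. By Jensen's inequality,
\begin{equation}\label{eq:trace}
 \tr B(h)^p\le\frac n{2\pi}\int_{-\pi}^\pi|h/f|^p\,fF_n\;,\qquad p=2,4\;.
\end{equation}
Since $|\dot f/f|\le C(1+|\log|\lambda||)$, the matrix $B(\dot f)$ has
Hilbert--Schmidt norm $O(\sqrt n)$ and operator norm $O(n^{1/4})$, uniformly in
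$\theta$. The terms of the last sum in (\ref{eq:score}) are independent and
centered given $X$, and have all moments. This proves (i).

For (iii), let $P$ be a real even trigonometric polynomial, and let
$\mathbf V=(X_{t+1}-X_t)_{1\le t<n}$. Let $Q_n$ be the centered version of
$\mathbf V'T_{n-1}(P)\mathbf V/2$, and let $S_n^X$ be the first term on the right
of (\ref{eq:score}). With $\chi=|1-\rme^{\rmi\lambda}|^2$,
\[
 2\|S_n^X-Q_n\|_2^2=\tr B(\dot f)^2-2\,\tr\{T_{n-1}(\chi\dot f)T_{n-1}(P)\}
 +\tr\{T_{n-1}(\chi f)T_{n-1}(P)\}^2\;.
\]
The symbols in the last two traces are continuous. Divided by $n$, these traces
converge to the mean values of the products of the symbols. Together with
(\ref{eq:trace}), this gives
\[
 \limsup_{n\to\infty}\frac1n\|S_n^X-Q_n\|_2^2
 \le\frac1{4\pi}\int_{-\pi}^\pi(\dot f/f-\chi fP)^2\;.
\]
As $\chi f$ is bounded and almost everywhere positive, the right side can be made
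arbitrarily small. Up to a bounded number of terms, $Q_n$ is a sum of shifts of
one quadratic function of finitely many increments. Also $\|Q_n\|_4\le C\sqrt n$,
because $\chi f$ is bounded. Adding the last sum in (\ref{eq:score}) proves (iii).
The same approximation shows that
$n^{-1}\var(S_n^X)\to(4\pi)^{-1}\int(\dot f/f)^2$. The two terms in
(\ref{eq:score}) are uncorrelated, so $\cI^c$ exists.

For (ii), write $N_n=\mathbf e'\zeta$, where $\mathbf e=\Sigma^{-1/2}\one/r_n$ is
a unit vector. The operator norm of $B(\dot f)/\sqrt n$ tends to zero.
Diagonalizing this matrix and computing characteristic functions shows that $N_n$
and $S_n^X/\sqrt n$ are asymptotically independent and Gaussian. For the last sum
in (\ref{eq:score}), apply Lyapunov's theorem given $X$, together with the ergodic
theorem. This gives the limit law of $\Delta_n^c$.

Finally, let $u_n=(u_{0,n},v_n)$ and $B_n=B(f_{\theta_0+v_n/\sqrt n}-f_{\theta_0})$.
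The functions $\sqrt n(f_{\theta_0+v_n/\sqrt n}/f_{\theta_0}-1)$ converge to
$\dot f/f$ for $\lambda\neq0$. For every $\epsilon>0$ they are eventually dominated
by $C|\lambda|^{-\epsilon}$. By (\ref{eq:trace}), $B_n-B(\dot f)/\sqrt n\to0$ in
Hilbert--Schmidt norm. So $B_n$ has bounded Hilbert--Schmidt norm, and its
operator norm tends to zero. The contribution of $X$ to $\log\cL_n^c(u_n)$ is
therefore
\begin{multline*}
 -\tfrac12\log\det(\mathrm{Id}+B_n)
 -\tfrac12(\zeta-u_{0,n}\mathbf e)'(\mathrm{Id}+B_n)^{-1}(\zeta-u_{0,n}\mathbf e)
 +\tfrac12|\zeta|^2\\
 =u_0N_n-\tfrac12u_0^2+S_n^X/\sqrt n-\tfrac14\tr B_n^2+o_P(1)\;.
\end{multline*}
The contribution of the channel is expanded by Taylor's formula, using the
envelope $\bar g$, the ergodic theorem and the identity
$\esp[\partial_\theta^2\log g_\theta]=-\esp[\partial_\theta\log g_\theta\,(\partial_\theta\log g_\theta)']$.
Adding the two contributions proves (ii).
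\end{proof}

\end{document}
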